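\documentclass[11pt, letterpaper]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{thmtools,thm-restate}
\usepackage{fullpage}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{openproblem}{Open Problem}

\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NP}{\ensuremath{\mathsf{NP}}}
\newcommand{\tO}{\widetilde{O}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cV}{\mathcal{V}}

\title{Hard Linear Maps over Finite Fields: Bounded-Depth Circuits,
Series-Parallel Circuits, and Dynamic Data Structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\sloppy
\maketitle

\begin{abstract}
Almost every $n \times n$ matrix over a finite field needs linear circuits
with nearly $n^2$ wires. For matrices over a fixed finite field that can be
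constructed in polynomial time, a lower bound of the form $n^{1+\varepsilon}$
has been missing even at depth two, and even when the construction may query
an \NP{} oracle. At depth three, the best known bound is $\Omega(n\log\log n)$.

Chukhin, Kulikov, Mihajlin, and Smirnova (STACS 2026) turned reductions into
generators of hard objects. If all matrices produced by a reduction have short
decompositions, a nondeterministic algorithm can guess them and run faster than
a hardness assumption permits.

We apply this idea to linear circuits, with diagonalization in place of the
assumption. Over every finite field, we construct the following in polynomial
time with an \NP{} oracle, unconditionally.
\begin{itemize}
  \item For every large $n$, an $n\times n$ matrix whose linear circuits of
  depth~$d$ need $n^{1+1/(100d)}$ wires, for all
  $2 \le d \le \sqrt{\log n}/500$. Dynamic linear data structures for this
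  matrix need time $n^{\Omega(1)}$ per operation.
  \item For infinitely many $n$, an $n\times n$ matrix whose series-parallel
  linear circuits, of any depth, have size~$\omega(n)$.
\end{itemize}
The main tool is a verified entrywise multiplication of matrices whose rank is
far above $\sqrt n$. It is based on Behrend's progression-free sets.
\end{abstract}

\clearpage
\tableofcontents
\clearpage

\section{Lower Bounds for Linear Maps}

How many operations does it take to multiply a fixed matrix by a vector?
The natural model for this question is a \emph{linear circuit}, in which every
gate computes a linear combination of its predecessors. Over $\F_2$, this is a
circuit of XOR gates. By counting, most $n\times n$ matrices over a fixed finite
field need $\Omega(n^2/\log n)$ wires. In 1977, Valiant~\cite{Val77} asked for
specific matrices that need a superlinear number of wires. He singled out two
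restricted models: circuits of logarithmic depth and series-parallel circuits.

\subsection*{Circuits of Bounded Depth}
An apparently simpler model has unbounded fan-in and constant depth~$d$.
Up to a factor depending on~$d$, the number of wires is then the least total
number of nonzero entries in a factorization $M=A_1A_2\dotsm A_d$.
It is a long-standing problem to construct a matrix that needs
$n^{1+\varepsilon}$ wires in this model, already for $d=2$;
see~\cite{Pud94,JS13,KV21}. Bounds of this strength are known when the entries
are algebraically complicated or the coefficients are small in absolute value.
A fixed finite field offers neither kind of leverage.

\subsection*{Hard Objects from Fast Verification}
Williams~\cite{Wil13} derived circuit lower bounds from algorithms that check a
compressed witness faster than the nondeterministic time hierarchy allows.
Alman and Chen~\cite{AC19} used this method to construct rigid matrices in
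polynomial time with an \NP{} oracle. We use the same notion of construction.
The oracle recognizes hard matrices, but no general method is known for
finding one with its help deterministically.

Our starting point is the work of Chukhin, Kulikov, Mihajlin, and
Smirnova~\cite{CKMS26}. They reduce MAX-3-SAT to sums of entrywise products of
matrices and guess, for each matrix, a sparse part and a low-rank part.
If such decompositions always exist, the sums can be evaluated quickly.
So, if MAX-3-SAT is hard, the reduction generates a matrix with no decomposition.
Their hardness assumption for MAX-3-SAT has since been refuted~\cite{ALPPW26},
but the method can be used with any problem that is hard for nondeterministic
algorithms.

\subsection{Our Contribution}
We use the method of~\cite{CKMS26} for the wire complexity of linear maps,
a problem that their paper does not study. Our main result solves the
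bounded-depth problem over every finite field, for constructions with an
\NP{} oracle.

\begin{restatable}{theorem}{thmdepth}\label{thm:depth}
For every finite field $\F$, there is a polynomial-time algorithm with an \NP{}
oracle that, on input $1^n$, outputs a matrix $M_n\in\F^{n\times n}$ with the
following property. For all sufficiently large $n$ and all integers
$2\le d\le\sqrt{\log n}/500$, every linear circuit of depth $d$ computing $M_n$
has at least $n^{1+1/(100d)}$ wires.
\end{restatable}

For $\F=\F_2$, the bound also holds for circuits with integer coefficients of
any magnitude, since these can be reduced modulo two.

The case $d=2$ has a standard interpretation~\cite{BL15}.
A \emph{dynamic linear data structure} for $M$ keeps linear forms of a
vector~$x$ in memory. It has update time $t_u$ if every $x_j$ occurs in at most
$t_u$ of the forms. It has query time $t_q$ if every coordinate of $Mx$ is a
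linear combination of at most $t_q$ of them.

\begin{restatable}{corollary}{cordynamic}\label{cor:dynamic}
For all sufficiently large $n$, every dynamic linear data structure for the
matrix of Theorem~\ref{thm:depth} has $t_u+t_q\ge n^{1/200}$.
\end{restatable}

Our second result concerns the model that Valiant's depth reductions produce.
One may precompute $n/4$ arbitrary linear forms. Each output must then be a
combination of a few inputs and precomputed forms.

\begin{restatable}{theorem}{thmcommon}\label{thm:common}
For every finite field $\F$, there is a polynomial-time algorithm with an \NP{}
oracle that, for infinitely many $n$, on input $1^n$ outputs a matrix
$M\in\F^{n\times n}$ with the following property. Whenever $M=S+QP$ and $P$ has
$n/4$ rows, some row of $[S\mid Q]$ has more than $2^{\sqrt{\log n}/500}$
nonzero entries.
\end{restatable}

This gives a superlinear bound in one of Valiant's two models.

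\begin{restatable}{corollary}{corsp}\label{cor:sp}
The matrices of Theorem~\ref{thm:common} require series-parallel linear
circuits of size~$\omega(n)$.
\end{restatable}

Both theorems follow from one win-win statement. We write $|S|$ for the number
of nonzero entries of~$S$.

\begin{restatable}{theorem}{thmwinwin}\label{thm:winwin}
For every finite field $\F$, there is a polynomial-time algorithm with an \NP{}
oracle that does the following. Let $n=2^{k^2}$ for a sufficiently large
integer~$k$, and let $K$ be a power of two with $2^{6k}\le K\le n^{1/100}$.
On input $(1^n,K)$, the algorithm outputs $M\in\F^{n\times n}$ that has at least
one of these properties:
\begin{itemize}
  \item every linear circuit for $M$, of any depth, has more than $Kn$ wires;
  \item whenever $M=S+QP$ and $P$ has $n/K^4$ rows, $|S|+|Q|>n^{1.1}$.
\end{itemize}
\end{restatable}

\subsection{Known Constructions}

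\subsubsection*{Polynomial Time}
The classical bounds come from superconcentrators and related
graphs~\cite{DDPW83,Pud94,RT00}. Over a fixed finite field, they apply to
generator matrices of good codes. G\'al, Hansen, Kouck\'y, Pudl\'ak, and
Viola~\cite{GHKPV13} proved that these need $\Omega(n(\log n/\log\log n)^2)$
wires at depth two and $\Omega(n\log\log n)$ wires at depth three. From depth
four on, the factor multiplying $n$ is $\log^*n$ or smaller. They also showed
that some good codes meet these bounds. The matrices in these results need no
oracle, unlike ours.

\subsubsection*{Large Fields and Bounded Coefficients}
Shoup and Smolensky~\cite{SS97} proved bounds of the form $n^{1+\Omega(1/d)}$
for matrices with algebraically independent or very large entries.
Kumar and Volk~\cite{KV21} obtained such bounds for matrices constructible in
time $\exp(n^{1-\Omega(1/d)})$, in characteristic zero or over large extension
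fields. Pudl\'ak~\cite{Pud00} proved bounds of the same form for explicit
matrices when the coefficients of the circuit are bounded in absolute value.
Theorem~\ref{thm:depth} has the same dependence on $d$, with a worse constant,
over fields as small as~$\F_2$.

\subsubsection*{Constructions with an NP Oracle}
A matrix is rigid if it is far, in Hamming distance, from all matrices of low
rank. Alman and Chen~\cite{AC19} derived depth-two lower bounds from their rigid
matrices. Bhangale, Harsha, Paradise, and Tal~\cite{BHPT24} improved the
construction to distance $\Omega(n^2)$ from rank $2^{\Omega(\log n/\log\log n)}$,
for infinitely many~$n$. By Lemma~\ref{lem:sparse} below, this gives
$n^{1+\Omega(1/\log\log n)}$ wires at depth two. To our knowledge, this was the
best bound in our setting, and at depth three or more the oracle had given no
improvement. The rigid Toeplitz matrices of Goldreich and Tal~\cite{GT18} give a
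polynomial gain at depth two, but they are found in time $2^{O(n)}$ with the
oracle.

\subsection{Discussion and Open Problems}
Our results have two main limitations. The first is the oracle, which we use
both to diagonalize and to find decompositions.

\begin{openproblem}
Prove Theorem~\ref{thm:depth} without the oracle, even for $d=2$.
\end{openproblem}

The second is that we do not reach logarithmic depth. A circuit of fan-in two,
size $O(n)$, and depth $O(\log n)$ has a decomposition as in
Theorem~\ref{thm:common} with $2^{(\log n)^{1-\delta}}$ nonzero entries per row,
for some $\delta>0$~\cite{Val77,DGW19}. Our exponent $1/2$ comes from the density
of Behrend's sets.

\begin{openproblem}
Improve the bound in Theorem~\ref{thm:common} to $2^{(\log n)^{1-o(1)}}$.
\end{openproblem}

\subsection*{Structure of the Paper}
Section~\ref{sec:ideas} outlines the argument, and Section~\ref{sec:prelim}
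collects definitions and standard tools. Section~\ref{sec:arith}, the technical
core, develops arithmetic on compressed matrices. Section~\ref{sec:generator}
proves Theorem~\ref{thm:winwin}. Section~\ref{sec:circuits} derives the other
results from it.

\section{Proof Ideas}\label{sec:ideas}

\subsection{From a Verifier to a Hard Matrix}
Call a matrix \emph{easy} if it has neither property in
Theorem~\ref{thm:winwin}. A nondeterministic computation of length $T$ can be
written as about $T/n^2$ entrywise quadratic equations in unknown $n\times n$
matrices. If all the matrices we meet are easy, the equations can be checked as
follows.
\begin{quote}
\begin{enumerate}
  \item Guess every unknown as a sparse matrix plus a matrix of rank $r=n/K^4$.
  \item Compute the left-hand side of every equation in the same form.
  \item Merge these into one matrix that is zero only if all of them are zero.
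  \item Expand this one matrix and inspect its entries.
\end{enumerate}
\end{quote}
This takes time about $Kn^2$, even when $T$ is noticeably larger. Diagonalization
rules out such a speedup, so one of the matrices is not easy. The oracle finds it.

Over the integers, one can test for zero by computing a sum of squares, as
in~\cite{Wil18,CGGM26}. Over a finite field, such a sum may vanish by accident.
Step~3 instead merges two matrices at a time, using a quadratic form whose only
zero is trivial. Thus steps 2 and~3 both come down to entrywise multiplication.

\subsection{Entrywise Products Above Rank \texorpdfstring{$\sqrt n$}{sqrt(n)}}
In~\cite{CKMS26}, the entrywise product of two matrices of rank $r$ is expanded
into $r^2$ terms of rank one. This compresses only for $r<\sqrt n$, whereas
circuits of depth $d$ give $r=n^{1-\Theta(1/d)}$. Three observations get around
this.

First, a moderate growth in rank can be undone. If $U$ and $V^T$ have far fewer
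than $n$ columns, their decompositions can be guessed and checked in full in
time far below $n^2$. Together they give a decomposition of $UV$ with rank $3r$.

Second, this lets us move entries around. Write the row and column indices as
$k$ digits in base $q=2^k$. Rearranging the entries according to one pair of
digits multiplies the rank by at most $q^2$. We undo this growth after each
digit. The sparse parts released along the way only add up.

Third, the ordinary matrix product preserves low rank. After a digitwise
rearrangement, one ordinary product contains the entrywise product on any
progression-free set of columns. Behrend's construction partitions the columns
into $2^{O(\sqrt{\log n})}$ such sets.

\section{Preliminaries}\label{sec:prelim}
The finite field $\F$ is fixed throughout. Logarithms are binary, and
$\tO(\cdot)$ hides factors polynomial in $\log n$. The entrywise product of $X$
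and $Y$ is $X\circ Y$. A sparse matrix is stored as a list of its nonzero entries.

Algorithms run on a random access machine with a constant number of registers,
words of $O(\log n)$ bits, and the usual instructions. Memory is initially zero,
apart from the input. A universal machine simulates every fixed program with
slowdown at most $\log^{c}n$ for large $n$, where $c$ is an absolute constant.

\subsection{Linear Circuits}
A \emph{linear circuit} is a directed acyclic graph whose edges, called wires,
are labeled by elements of~$\F$. It has $n$ inputs, which have in-degree zero,
and $n$ designated outputs. Every node other than an input is a gate. It computes
the linear combination of its predecessors given by the labels. The \emph{size}
is the number of wires, and the \emph{depth} is the length of a longest path.

The circuit computes the matrix $M$ whose entry $M[i,j]$ is the sum, over paths
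from input $j$ to output $i$, of the product of the labels. Given a circuit of
size $W$, one computes $Mv$ in time $\tO(W+n)$. Traversing the wires backwards
gives $M^Tv$ in the same time. A circuit for $M$ yields one for every submatrix
of $M$, with no increase in size or depth.

A circuit is \emph{series-parallel} if it has fan-in at most two and its nodes
have integer labels $\ell$ such that $\ell(u)<\ell(v)$ for every wire $(u,v)$,
and no two wires $(u,v)$, $(u',v')$ satisfy $\ell(u)<\ell(u')<\ell(v)<\ell(v')$.
The next result is used only for Corollary~\ref{cor:sp}.

\begin{theorem}[\cite{Val77,Cal08}]\label{thm:valiant}
For all $C,\varepsilon>0$ there is $h$ such that every series-parallel circuit
with at most $Cn$ wires has a set of at most $\varepsilon n$ wires whose removal
leaves no path longer than~$h$.
\end{theorem}

\subsection{Sparse Products and Progression-Free Sets}
We use the split into heavy and light indices from sparse matrix
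multiplication~\cite{YZ05}.

\begin{lemma}\label{lem:sparse}
Let $1\le r\le n$. Given sparse matrices $A$ and $B$ with all dimensions at most
$n$, one can write $AB=S+UV$, where $U$ has $r$ columns and $|S|\le|A||B|/r$, in
time $\tO(nr+|A|+|B|+|A||B|/r)$.
\end{lemma}
\begin{proof}
Let $U$ consist of the $r$ columns of $A$ with the most nonzero entries, and let
$V$ consist of the corresponding rows of $B$. Pad with zeros if there are fewer
than $r$ columns. Every other column of $A$ has at most $|A|/r$ nonzero entries.
So the rest of $AB$ involves at most $|A||B|/r$ nonzero products of entries, and
we list them.
\end{proof}

We also need Behrend's construction~\cite{Beh46}. Let $q$ be even, and identify
$\Z_q$ with $\{0,\dotsc,q-1\}$. The two \emph{halves} of $\Z_q$ are
$\{0,\dotsc,q/2-1\}$ and $\{q/2,\dotsc,q-1\}$.

\begin{lemma}\label{lem:behrend}
The group $\Z_q^k$ can be partitioned into at most $2^kkq^2$ classes with the
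following properties. Every class $D$ lies in a product
$I_1\times\dotsb\times I_k$ of halves. If $a,b,c\in D$ and $a+b=2c$, then $a=b=c$.
\end{lemma}
\begin{proof}
Classify $a$ by the halves containing its digits and by the integer
$\|a\|^2=\sum_l a_l^2<kq^2$. For $a,b,c$ in one class, $|a_l+b_l-2c_l|<q$ for
all~$l$. Hence, if $a+b=2c$ holds in $\Z_q^k$, it holds over the integers. Then
$\|a-b\|^2=2\|a\|^2+2\|b\|^2-4\|c\|^2=0$, so $a=b=c$.
\end{proof}

\subsection{Computations as Matrix Equations}
Let $n$ be a power of two, and index rows and columns by strings of $\log n$
bits. For such strings $u,v$, put $X^{u,v}[i,j]=X[i\oplus u,j\oplus v]$.

\begin{definition}
A \emph{matrix system of size $H$} has unknowns $X_1,\dotsc,X_H\in\F^{n\times n}$
and two kinds of conditions:
\begin{itemize}
  \item $O(\log n)$ \emph{boundary conditions} $X_a=C$, where $C$ is a given matrix;
  \item at most $H$ \emph{local conditions} $p(X_a^{u,v},X_b,X_c)=0$, where $p$
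  is a polynomial of degree at most two, applied entrywise.
\end{itemize}
\end{definition}

The following is the usual sorting proof of the quasilinear Cook--Levin theorem
(see~\cite{GS89}), arranged in blocks.

\begin{lemma}\label{lem:cook}
Fix a nondeterministic machine $\cD$. Given $x\in\{0,1\}^{n^2}$ and
$n^2\le T'\le n^3$, one can construct in time $\tO(n^2)$ a matrix system of size
$\tO(T'/n^2)$ that has a solution if and only if $\cD$ accepts $x$ within $T'$ steps.
\end{lemma}
\begin{proof}
Let $2^\mu$ be the least power of two exceeding $n^2+T'$. An \emph{array} is a
function $A\colon\{0,1\}^\mu\to\F$. We store it in $2^\mu/n^2$ unknowns, using
the last $2\log n$ bits of a position $z$ as the row and column index. Each of
the following requirements takes $O(2^\mu/n^2)$ local conditions:
\begin{itemize}
  \item $A$ is Boolean, or $A$ equals a given constant, or $A=1-B\circ C$;
  \item $A(z)=B(z\oplus v)$ for all $z$, where $v$ is fixed;
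  \item $A(z)$ is the $l$-th bit of $z$, or $A$ is $x$ followed by zeros.
\end{itemize}
The last item also uses $2\log n+1$ boundary conditions in total: one for $x$,
and one for each bit of the row and column index.

With polylogarithmically many arrays, we can therefore evaluate a Boolean circuit
of polylogarithmic size at all positions $z$ at once. Its inputs may be bits of
$z$ and entries of earlier arrays at positions $z\oplus v$, for fixed strings~$v$.
It may also read position $z+1$, since $z+1=z\oplus v$ for one of the $\mu$
strings $v=0\dotsm01\dotsm1$, and $z$ determines which. We can also sort $2^\mu$
records of $O(\log n)$ bits. Indeed, Batcher's bitonic network~\cite{Bat68} has
$O(\mu^2)$ rounds. Each round compares the positions that differ in one fixed
bit, in a direction determined by the position.

Now describe a run by $2^\mu$ records, stored in $O(\log n)$ Boolean arrays.
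The first $n^2$ steps write $x$ into memory. The remaining steps are those of
$\cD$, which idles after halting. Record $z$ holds the number $z$, the registers
before step $z$, the address accessed, and the contents of that cell before and
after the step. We require that the first $n^2$ steps and the initial registers
are correct, that consecutive records obey the program, and that $\cD$ has
accepted after $T'$ of its steps. Finally, we sort the records by address and
then by $z$. The old contents in each record must equal the new contents in the
preceding record if their addresses agree, and must be zero otherwise.
These requirements hold exactly for the accepting runs.
\end{proof}

\section{Arithmetic on Compressed Matrices}\label{sec:arith}
In this section and the next, $n=2^{k^2}$ and $K$ are as in
Theorem~\ref{thm:winwin}, and
\[
  q=2^k,\qquad r=n/K^4,\qquad w=n^{1.1}.
\]
Thus $n=q^k$, and $q$ grows faster than every power of $\log n$. We will use
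\begin{equation}\label{eq:params}
  q^6\le K\le n^{0.01},\qquad r\ge n^{0.96},\qquad
  w/r\le n^{0.14},\qquad nr\ge n^{1.96}.
\end{equation}

A \emph{small circuit} for $M\in\F^{n\times n}$ is one with at most $Kn$ wires.
A \emph{splitting} of $M$ is a decomposition $M=S+QP$ in which $P$ has $r$ rows
and $|S|+|Q|\le w$. These take $\tO(Kn)$ and $\tO(nr)$ bits to write down,
respectively. A matrix is \emph{easy} if it has both.

Our procedures may \emph{request} a small circuit or a splitting for a matrix
they have computed. A matrix with smaller dimensions is padded with zeros to
size $n\times n$, and the answer is restricted to the original rows and columns.
Answers are read from an untrusted proof string. Malformed or oversized answers
are rejected.

\begin{definition}
A procedure \emph{certifies} an object if the following two conditions hold.
For every proof string, it either rejects or outputs a correct object.
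If all its requests are answered correctly, it does not reject.
\end{definition}

This property is preserved when procedures are composed.

A \emph{representation} of $X\in\F^{n\times n}$ is a triple $(S,U,V)$ with
$X=S+UV$, where $S$ is stored as a list and $U,V$ are stored in full.
Its \emph{weight} is $|S|$, and its \emph{width} is the number of columns of~$U$.
The width can be increased by padding with zeros. When representations are added,
their widths add and their weights at most add. Permuting rows or columns,
multiplying by a scalar, and zeroing columns increase neither.

\subsection{Thin Matrices}

\begin{lemma}\label{lem:thin}
Let $r\le\rho\le n$, and let $U\in\F^{n\times\rho}$ and $V\in\F^{\rho\times n}$
be given. Each of the following can be certified in time $\tO(\rho Kn)$:
\begin{enumerate}
  \item[(a)] the product of given $A\in\F^{a\times b}$ and $B\in\F^{b\times c}$,
  where $a,b,c\le n$ and at least two of $a,b,c$ are at most $\rho$; the proof
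  string is a single small circuit;
  \item[(b)] a splitting of $U$;
  \item[(c)] the product $SU$, for a given $S\in\F^{n\times n}$ with $|S|\le n^{1.7}$;
  \item[(d)] the entries of $UV$ at any given list of at most $n^{1.7}$ positions;
  \item[(e)] a representation of $UV$ of width $3r$ and weight at most $n^{1.24}$.
\end{enumerate}
\end{lemma}
\begin{proof}
By~\eqref{eq:params}, any cost of $\tO(n^{1.96})$ fits within the time bound.

(a) One of $a,c$ is at most $\rho$. Transposing the product if necessary, assume
$c\le\rho$. Then also $\min(a,b)\le\rho$. Request a small circuit for~$A$.
If $b\le\rho$, check it on the $b$ unit vectors. Otherwise, run it backwards on
the $a$ unit vectors and compare with $A^T$. Then apply it to the $c$ columns of
$B$. This takes at most $2\rho$ evaluations.

(b) Request a splitting $U=S_1+Q_1P_1$. The product $Q_1P_1$ has dimensions
$n,r,\rho$. Compute it by~(a), and check the equality entry by entry.
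We use this splitting in the remaining parts.

(c) We have $SU=SS_1+(SQ_1)P_1$. Apply Lemma~\ref{lem:sparse} to $SS_1$ and to
$SQ_1$. This is fast enough because $|S|w/r\le n^{1.84}$. Each result has the
form $S'+U'V'$, where $U'$ is $n\times r$ and $V'$ has at most $\rho$ columns.
Expand both by~(a), and then multiply $SQ_1$ by $P_1$ using~(a).

(d) Compute $P_1V$ by~(a). Then
\[
  UV=[\,S_1\mid Q_1\,]\begin{bmatrix}V\\ P_1V\end{bmatrix}.
\]
Take the $r$ rows of $[S_1\mid Q_1]$ with the most nonzero entries. Compute the
corresponding rows of $UV$ in full by~(a), as a product with dimensions
$r,\rho,n$. Every other row of $[S_1\mid Q_1]$ has at most $w/r$ nonzero entries.
So each remaining position costs $\tO(n^{0.14})$, for a total of $\tO(n^{1.84})$.

(e) Apply (b) to $V^T$ and transpose. This gives $V=S_2+P_2Q_2$, where $P_2$ is
$\rho\times r$ and $|S_2|\le w$. Then
\[
  UV=S_1S_2+Q_1(P_1V)+(S_1P_2)Q_2.
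\]
Compute $P_1V$ and $S_1P_2$ by~(a). The last two terms then have width $r$ each.
Lemma~\ref{lem:sparse} represents $S_1S_2$ with width $r$ and weight at most
$w^2/r\le n^{1.24}$.
\end{proof}

\subsection{Moving Entries}
Identify row and column indices with $\Z_q^k$. A \emph{relabeling} is a tuple
$\pi=(\pi_1,\dotsc,\pi_k)$ of injective partial maps from $\Z_q^2$ to $\Z_q^2$.
The matrix $\pi(X)$ is obtained by moving the entry of $X$ at $(i,j)$ to
$(i',j')$, where $(i'_l,j'_l)=\pi_l(i_l,j_l)$ for all~$l$. The entry is discarded
if some $\pi_l(i_l,j_l)$ is undefined. Positions that receive no entry are zero.

\begin{lemma}\label{lem:relabel}
Given a relabeling $\pi$ and a representation of $X$ of width at most $7r$ and
weight $z\le n^{1.7}$, one can certify a representation of $\pi(X)$ of width $3r$
and weight at most $z+kn^{1.24}$ in time $\tO(q^2rKn)$.
\end{lemma}
\begin{proof}
Apply $\pi_1,\dotsc,\pi_k$ one at a time, each to its own digit. For digit $l$,
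let $E_{a'a}$ be the $0/1$ matrix with a one at $(i',i)$ exactly when $i'_l=a'$,
$i_l=a$, and all other digits of $i$ and $i'$ agree. The $l$-th step is the
linear map
\[
  \varphi(X)=\sum_{\pi_l(a,b)=(a',b')}E_{a'a}\,X\,E_{bb'},
\]
which has at most $q^2$ terms. Let $X=S+UV$ be the current representation.
We compute $\varphi(S)$ directly from the list, and $|\varphi(S)|\le|S|$.
Also $\varphi(UV)=\sum(E_{a'a}U)(VE_{bb'})$ has width at most $7q^2r\le n$, and
its factors are obtained by copying rows of $U$ and columns of~$V$.
Lemma~\ref{lem:thin}(e) with $\rho=7q^2r$ brings the width back to $3r$ and adds
at most $n^{1.24}$ to the weight. There are $k\le\log n$ steps.
\end{proof}

\subsection{Entrywise Products}
Identity~\eqref{eq:rs} below is the construction of Ruzsa and
Szemer\'edi~\cite{RS78}. The fact that one matrix product contains
$n^{2-o(1)}$ independent scalar products is also known from Strassen's
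work~\cite{Str88}. Here we carry out this embedding on representations.

\begin{lemma}\label{lem:hadamard}
Given representations of $Y$ and $Z$ of width $3r$ and weight zero, one can
certify a representation of $Y\circ Z$ of width $3r$ and weight at most
$n^{1.53}$ in time $\tO(q^5rKn)$.
\end{lemma}
\begin{proof}
Lemma~\ref{lem:behrend} partitions the columns into at most $kq^3$ classes.
For a class $D$, write $X_D$ for the matrix $X$ with all columns outside $D$ set
to zero. We compute $(Y\circ Z)_D$ for each class separately.

Fix $D\subseteq I_1\times\dotsb\times I_k$. Define relabelings
$\alpha,\beta,\gamma$ on each digit by
\[
  \alpha_l(x,a)=(x,x+a),\qquad
  \beta_l(x,a)=(x+a,x+2a),\qquad
  \gamma_l(x,x+2c)=(x,c)\ \text{ for } c\in I_l.
\]
The first two are bijections of $\Z_q^2$. The third is well defined and
injective, since $c\mapsto2c$ is injective on a half of $\Z_q$.

Let $A=\alpha(Y_D)$ and $B=\beta(Z_D)$. Both matrices vanish at $(i,j)$ unless
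$j-i\in D$. Hence, for $x\in\Z_q^k$ and $c\in D$,
\begin{equation}\label{eq:rs}
\begin{split}
  (AB)[x,x+2c]
  &=\sum_{\substack{a,b\in D\\ a+b=2c}}A[x,x+a]\,B[x+a,x+a+b]\\
  &=A[x,x+c]\,B[x+c,x+2c]=Y[x,c]\,Z[x,c].
\end{split}
\end{equation}
In other words, $(Y\circ Z)_D=\gamma(AB)_D$.

By Lemma~\ref{lem:relabel}, we obtain $A=S_A+U_AV_A$ and $B=S_B+U_BV_B$, each of
width $3r$ and weight at most $kn^{1.24}$. Then
\[
  AB=S_AS_B+(S_AU_B)V_B+U_A\bigl(V_AS_B+(V_AU_B)V_B\bigr).
\]
Compute $S_AU_B$ and $(V_AS_B)^T$ by Lemma~\ref{lem:thin}(c), and
$(V_AU_B)V_B$ by two uses of Lemma~\ref{lem:thin}(a), all with $\rho=3r$.
Apply Lemma~\ref{lem:sparse} to $S_AS_B$. This represents $AB$ with width $7r$
and weight at most $k^2n^{2.48}/r\le k^2n^{1.52}$. Now apply $\gamma$ by
Lemma~\ref{lem:relabel} and zero the columns outside~$D$. We get a representation
of $(Y\circ Z)_D$ of width $3r$ and weight at most $2k^2n^{1.52}$.
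The time for one class is $\tO(q^2rKn)$.

The sum over all classes has width at most $3kq^3r\le n$. One more use of
Lemma~\ref{lem:thin}(e) reduces this to $3r$ in time $\tO(q^3rKn)$.
Since $q^3\le n^{0.005}$, the final weight is at most
$2k^3q^3n^{1.52}+n^{1.24}\le n^{1.53}$ for large~$n$.
\end{proof}

As in~\cite{CKMS26}, the sparse parts of the operands are treated separately,
position by position. This keeps the growth of the weight additive, so the
operation can be repeated many times.

\begin{lemma}\label{lem:entrywise}
Let $p$ be a polynomial of degree at most two in three variables. Given
representations of $Y_1,Y_2,Y_3$ of width at most $3r$ and total weight
$z\le n^{1.7}$, one can certify a representation of $p(Y_1,Y_2,Y_3)$ of width
$3r$ and weight at most $z+n^{1.6}$ in time $\tO(n^2/(qK^2))$.
\end{lemma}
\begin{proof}
Write $Y_i=S_i+L_i$, where $L_i=U_iV_i$. The matrix $p(L_1,L_2,L_3)$ is a linear
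combination of the all-ones matrix, the three matrices $L_i$, and six products
$L_i\circ L_j$. By Lemma~\ref{lem:hadamard}, we can represent it with width at
most $28r$ and weight at most $6n^{1.53}$. After Lemma~\ref{lem:thin}(e), the
width is $3r$ and the weight is at most $n^{1.6}$.

The difference $p(Y_1,Y_2,Y_3)-p(L_1,L_2,L_3)$ vanishes outside the at most $z$
positions where some $S_i$ is nonzero. Compute $L_1,L_2,L_3$ at these positions
by Lemma~\ref{lem:thin}(d). This determines the difference, which we add to the
sparse part. The total time is $\tO(q^5rKn)$, and
$q^5rKn=q^5n^2/K^3\le n^2/(qK^2)$.
\end{proof}

\section{A Generator of Hard Matrices}\label{sec:generator}
We first show that easy matrices give short proofs of solvability for matrix
systems.

\begin{lemma}\label{lem:verifier}
There is a deterministic verifier that takes $K$, a matrix system of size
$H=\tO(qK)$, and a proof string of $n^2/2$ bits, and runs in time $\tO(Kn^2)$.
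For large $n$, it has the following properties.
\begin{enumerate}
  \item If it accepts, then the system has a solution.
  \item Given a solution, a polynomial-time algorithm with an \NP{} oracle finds
  either an accepted proof string or an $n\times n$ matrix that is not easy.
\end{enumerate}
\end{lemma}
\begin{proof}
Fix an irreducible polynomial $y^2+\lambda_1y+\lambda_0$ over $\F$, and let
$\Phi(y,z)=y^2+\lambda_1yz+\lambda_0z^2$. Then $\Phi(y,z)=0$ if and only if
$y=z=0$. The verifier works as follows.
\begin{quote}
\begin{enumerate}
  \item For each $a\le H$, read $S_a,Q_a,P_a$ with the dimensions and sparsity
  of a splitting. Define $X_a=S_a+Q_aP_a$. This is a representation of width $r$
  and weight at most~$w$.
  \item Set $R=0$. For each local condition, certify a representation of its
  left-hand side $E$, and then replace $R$ by $\Phi(R,E)$, applied entrywise.
  Both operations use Lemma~\ref{lem:entrywise}.
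  \item Expand $R$, and every $X_a$ that occurs in a boundary condition, by
  Lemma~\ref{lem:thin}(a) with $\rho=n$. Accept if $R=0$ and all boundary
  conditions hold.
\end{enumerate}
\end{quote}

Each $E$ has weight at most $3w+n^{1.6}$, so each local condition adds at most
$3w+2n^{1.6}\le3n^{1.6}$ to the weight of~$R$. By~\eqref{eq:params},
$H\le n^{0.02}$ for large~$n$. Hence the total weight in every use of
Lemma~\ref{lem:entrywise} is below $n^{1.7}$, as required.

Step~1 takes time $\tO(Hnr)$, and step~2 takes time $\tO(Hn^2/(qK^2))$.
Both are $\tO(n^2/K)$, which also bounds the number of proof bits they read.
Step~3 takes time $\tO(Kn^2)$, but reads only $O(\log n)$ small circuits, that is,
$\tO(Kn)$ bits. So $n^2/2$ proof bits suffice.

Suppose that the verifier accepts. Then every certified object is correct for
the matrices $X_a$ defined in step~1. By the choice of $\Phi$, the final $R$ is
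zero only if every $E$ is zero. Thus the $X_a$ form a solution.

Conversely, let a solution be given. The existence of a small circuit and the
existence of a splitting are \NP{} properties, so the oracle finds these objects
whenever they exist. Find splittings of the matrices in the solution and use
them in step~1. Then simulate the verifier, answering each request with the help
of the oracle. If a required circuit or splitting does not exist, output the
corresponding padded matrix, which is not easy. Otherwise no check fails, and
the answers form an accepted proof.
\end{proof}

It remains to find a solvable system with no accepted proof. We use the
diagonalization of Fortnow and Santhanam~\cite{FS16} against short witnesses,
together with the binary search of Chen, Lyu, and Williams~\cite{CLW20}.
The proof below includes both.

\thmwinwin*
\begin{proof}
We have to find a matrix that is not easy. Let $g=n^2/2$ and $T=qKn^2$.
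Identify $\{0,1\}^g$ with $\{0,\dotsc,2^g-1\}$. For a deterministic program $e$
and $y\in\{0,1\}^g$, let $x_y$ be an encoding of $(e,K,y)$, padded to $n^2$ bits.
Below, $e$ is said to accept a pair only if it does so within $T$ steps.

\emph{The diagonal machine.}
Let $\cD$ be a nondeterministic machine that accepts $x_y$ if and only if
\begin{enumerate}
  \item[(i)] $e$ does not accept $(x_0,y)$, and
  \item[(ii)] $y=2^g-1$, or $e$ accepts $(x_{y+1},\sigma)$ for some
  $\sigma\in\{0,1\}^g$.
\end{enumerate}
This single machine reads $e$ from its input and simulates it at most twice.
There is an absolute constant $c'$ such that, for every fixed $e$ and all large
$n$, it halts within $T'=T\log^{c'}n\le n^3$ steps.

\emph{The verifier.}
Let $\cV$ be the following program. On input $(x,\sigma)$, it reads $K$ from $x$
and builds the system of Lemma~\ref{lem:cook} for $\cD$, $x$, and $T'$.
This system has size $\tO(qK)$. It then runs the verifier of
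Lemma~\ref{lem:verifier} with the proof string~$\sigma$. The running time is
$\tO(Kn^2)$, which is below $T$ for large~$n$. If $\cV$ accepts $(x,\sigma)$,
then $\cD$ accepts~$x$.

\emph{An accepted input with no proof.}
Take $e=\cV$. For $y<2^g$, let $f(y)=1$ if $\cV$ accepts $(x_y,\sigma)$ for some
$\sigma$, and let $f(y)=0$ otherwise. Put $f(2^g)=1$. If $y<2^g$ and $f(y)=1$,
then $\cD$ accepts $x_y$. In that case (i) holds for $y$, and $f(y+1)=1$.

Suppose that $f(0)=1$. By induction, (i) holds for all $y$. This says that
$f(0)=0$, a contradiction. Hence $f(0)=0$, and so (i) does hold for all~$y$.
Since $f(0)=0$ and $f(2^g)=1$, binary search with $g$ oracle queries finds $y$
with $f(y)=0$ and $f(y+1)=1$. For this $y$, both (i) and~(ii) hold, so $\cD$
accepts~$x_y$.

\emph{The hard matrix.}
The system that $\cV$ builds for $x_y$ therefore has a solution, and we find one
with the oracle. Since $f(y)=0$, the system has no accepted proof. The algorithm
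from the second part of Lemma~\ref{lem:verifier} must then output a matrix that
is not easy.
\end{proof}

\section{Circuit Lower Bounds}\label{sec:circuits}

\subsection{Bounded Depth}
A shallow circuit gives a splitting once its gates of large fan-in are
precomputed. This step is standard; see, for example,~\cite{Vio19}.

\thmdepth*
\begin{proof}
Denote the required dimension by $N$. Let $k$ be the largest integer with
$k2^{k^2}\le N$, and let $n=2^{k^2}$. For large $N$, we have $\log N\le k^2+3k$
and $\sqrt{\log N}/500\le k/400$.

Fix an integer $2\le d\le k/400$, and let $K=2^{\lfloor k^2/(50d)\rfloor}$.
Then $2^{6k}\le K\le n^{1/100}$. Let $M^{(d)}$ be the matrix that
Theorem~\ref{thm:winwin} gives for $n$ and~$K$. Suppose that it has a circuit of
depth at most $d$ with at most $Kn$ wires.

Call a gate \emph{heavy} if it has more than $K^5$ incoming wires. There are at
most $n/K^4$ heavy gates. Let the rows of $P$ be the linear forms they compute,
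padded with zero rows to $n/K^4$ rows. By induction on $j$, a node at depth at
most $j$ is a linear combination of at most $K^{5j}$ inputs and heavy gates.
Thus $M^{(d)}=S+QP$ with $|S|+|Q|\le nK^{5d}\le n^{1.1}$. So $M^{(d)}$ has neither
property in Theorem~\ref{thm:winwin}, a contradiction.

Output the block-diagonal matrix with blocks $M^{(d)}$ for $2\le d\le k/400$,
padded with zeros to size $N\times N$. A circuit of depth $d$ with $W$ wires for
this matrix yields one for $M^{(d)}$. Since $k^2/(100d)\ge4k$, we get
\[
  \log W\ \ge\ k^2+\frac{k^2}{50d}-1
  \ \ge\ k^2+\frac{k^2}{100d}+4k-1
  \ \ge\ (k^2+3k)\Bigl(1+\frac1{100d}\Bigr).
\]
Hence $W\ge N^{1+1/(100d)}$.
\end{proof}

\cordynamic*
\begin{proof}
The stored forms are the middle layer of a depth-two circuit with at most
$n(t_u+t_q)$ wires.
\end{proof}

\subsection{Series-Parallel Circuits}

\thmcommon*
\begin{proof}
Let $k$ be large, and put $n=2^{k^2}$, $K=2^{6k}$, and
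$t=\lfloor2^{k/500}\rfloor$. Call a $\nu\times\nu$ matrix \emph{reducible} if it
equals $S+QP$, where $P$ has $\nu/4$ rows and every row of $[S\mid Q]$ has at
most $t$ nonzero entries. The oracle finds such a decomposition whenever one
exists. We show how to find a matrix that is not reducible, of some size
$\sqrt n\le\nu\le n$.

\emph{One halving step.}
Let $M=S+QP$ be reducible. Split the columns of $Q$ into columns with at most
$4t$ nonzero entries each, duplicating the corresponding rows of~$P$. This needs
at most $\nu/4+t\nu/(4t)=\nu/2$ columns, so we may take $P$ to be
$(\nu/2)\times\nu$. If $P^T$, padded to a square, is also reducible, the same
argument gives $P^T=S'+Q'P'$ with $P'$ of size $(\nu/2)\times(\nu/2)$. Then
\[
  M=\bigl(S+Q(S')^T\bigr)+Q\,(P')^T(Q')^T,
  \qquad \bigl|S+Q(S')^T\bigr|\le t\nu+4t^2\nu\le5t^2\nu.
\]

\emph{Iteration.}
Start from the matrix $M_0$ that Theorem~\ref{thm:winwin} gives for $n$ and $K$.
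Repeat the halving step while the current size $\nu_j=n/2^j$ is at least
$\sqrt n$. Suppose that all matrices encountered are reducible. We obtain
\[
  M_j=S_j+A_jM_{j+1}B_j,\qquad |S_j|\le5t^2\nu_j,\qquad |A_j|,|B_j|\le t\nu_j,
\]
where every column of $A_j$ and every row of $B_j$ has at most $4t$ nonzero
entries. The last matrix has fewer than $n$ entries. Hence $M_0$ has a circuit
with at most $\sum_j7t^2\nu_j+n\le15t^2n\le Kn$ wires.

Now unfold only the first $J=24k$ steps, so that $\nu_J=n/K^4$:
\[
  M_0=\sum_{j<J}A_0\dotsm A_{j-1}\,S_j\,B_{j-1}\dotsm B_0
  \;+\;(A_0\dotsm A_{J-1})(M_JB_{J-1}\dotsm B_0).
\]
Multiplying by some $A_j$ on the left, or by some $B_j$ on the right, increases
the number of nonzero entries by a factor of at most $4t$. So the sum has at most
$\sum_{j<J}(16t^2)^j\cdot5t^2n\le n(16t^2)^J$ nonzero entries. The matrix
$A_0\dotsm A_{J-1}$ has at most $n(4t)^J$. For large $k$, the total is at most
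\[
  2n(16t^2)^J\le n\cdot2^{1+96k+0.096k^2}\le n^{1.1}.
\]
Thus $M_0$ has neither property in Theorem~\ref{thm:winwin}, a contradiction.
The process therefore meets a $\nu\times\nu$ matrix that is not reducible.
Since $\sqrt{\log\nu}\le k$, this matrix has the property claimed in the theorem.

Finally, on input $1^\nu$, run the process for every sufficiently large $k$ with
$\nu\le2^{k^2}\le\nu^2$. If some run returns a matrix of size $\nu$, output it.
This takes polynomial time and succeeds for infinitely many~$\nu$.
\end{proof}

\corsp*
\begin{proof}
Fix $C$, and suppose that such a matrix $M$ has a series-parallel circuit with at
most $Cn$ wires. Apply Theorem~\ref{thm:valiant} with $\varepsilon=1/4$, and let
the rows of $P$ be the linear forms at the tails of the removed wires. Every
output is a linear combination of at most $2^{h+1}$ inputs and rows of~$P$.
Since $h$ depends only on $C$, this contradicts Theorem~\ref{thm:common} once $n$
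is large.
\end{proof}

\begin{thebibliography}{GHKPV13}

\bibitem[AC19]{AC19}
J.~Alman and L.~Chen.
Efficient construction of rigid matrices using an NP oracle. FOCS 2019.

\bibitem[ALPPW26]{ALPPW26}
J.~Alman, B.~Li, N.~Pant, K.~Pratt, and R.~Williams.
Finding hypercliques faster than brute force. arXiv:2611.05082, 2026.

\bibitem[Bat68]{Bat68}
K.~E. Batcher.
Sorting networks and their applications. AFIPS Spring Joint Computer Conference, 1968.

\bibitem[Beh46]{Beh46}
F.~A. Behrend.
On sets of integers which contain no three terms in arithmetical progression.
\emph{Proc. Natl. Acad. Sci. USA}, 1946.

\bibitem[BHPT24]{BHPT24}
A.~Bhangale, P.~Harsha, O.~Paradise, and A.~Tal.
Rigid matrices from rectangular PCPs. \emph{SIAM J. Comput.}, 2024.

\bibitem[BL15]{BL15}
J.~Brody and K.~G. Larsen.
Adapt or die: Polynomial lower bounds for non-adaptive dynamic data structures.
\emph{Theory of Computing}, 2015. arXiv:1208.2846.

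\bibitem[Cal08]{Cal08}
C.~Calabro.
A lower bound on the size of series-parallel graphs dense in long paths. ECCC, 2008.

\bibitem[CGGM26]{CGGM26}
N.~Chukhin, K.~Gajulapalli, A.~Golovnev, and I.~Mihajlin.
A little derandomization goes a long way: Unconditional circuit lower bounds
using low-degree PIT. arXiv:2611.07972, 2026.

\bibitem[CKMS26]{CKMS26}
N.~Chukhin, A.~S. Kulikov, I.~Mihajlin, and A.~Smirnova.
Conditional complexity hardness: Monotone circuit size, matrix rigidity, and
tensor rank. STACS 2026. First posted on arXiv in November 2024.

\bibitem[CLW20]{CLW20}
L.~Chen, X.~Lyu, and R.~Williams.
Almost-everywhere circuit lower bounds from non-trivial derandomization. FOCS 2020.

\bibitem[DDPW83]{DDPW83}
D.~Dolev, C.~Dwork, N.~Pippenger, and A.~Wigderson.
Superconcentrators, generalizers and generalized connectors with limited depth.
STOC 1983.

\bibitem[DGW19]{DGW19}
Z.~Dvir, A.~Golovnev, and O.~Weinstein.
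Static data structure lower bounds imply rigidity. STOC 2019. arXiv:1811.02725.

\bibitem[FS16]{FS16}
L.~Fortnow and R.~Santhanam.
New non-uniform lower bounds for uniform classes. CCC 2016.

\bibitem[GHKPV13]{GHKPV13}
A.~G\'al, K.~A. Hansen, M.~Kouck\'y, P.~Pudl\'ak, and E.~Viola.
Tight bounds on computing error-correcting codes by bounded-depth circuits with
arbitrary gates. \emph{IEEE Trans. Inf. Theory}, 2013.

\bibitem[GS89]{GS89}
Y.~Gurevich and S.~Shelah.
Nearly linear time. Logic at Botik, 1989.

\bibitem[GT18]{GT18}
O.~Goldreich and A.~Tal.
Matrix rigidity of random Toeplitz matrices. \emph{Comput. Complexity}, 2018.

\bibitem[JS13]{JS13}
S.~Jukna and I.~Sergeev.
Complexity of linear Boolean operators.
\emph{Found. Trends Theor. Comput. Sci.}, 2013.

\bibitem[KV21]{KV21}
M.~Kumar and B.~L. Volk.
Lower bounds for matrix factorization. \emph{Comput. Complexity}, 2021.
arXiv:1904.01182.

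\bibitem[Pud94]{Pud94}
P.~Pudl\'ak.
Communication in bounded depth circuits. \emph{Combinatorica}, 1994.

\bibitem[Pud00]{Pud00}
P.~Pudl\'ak.
A note on the use of determinant for proving lower bounds on the size of linear
circuits. \emph{Inf. Process. Lett.}, 2000.

\bibitem[RS78]{RS78}
I.~Z. Ruzsa and E.~Szemer\'edi.
Triple systems with no six points carrying three triangles.
\emph{Colloq. Math. Soc. J\'anos Bolyai} 18, 1978.

\bibitem[RT00]{RT00}
J.~Radhakrishnan and A.~Ta-Shma.
Bounds for dispersers, extractors, and depth-two superconcentrators.
\emph{SIAM J. Discrete Math.}, 2000.

\bibitem[SS97]{SS97}
V.~Shoup and R.~Smolensky.
Lower bounds for polynomial evaluation and interpolation problems.
\emph{Comput. Complexity}, 1997.

\bibitem[Str88]{Str88}
V.~Strassen.
The asymptotic spectrum of tensors. \emph{J. Reine Angew. Math.}, 1988.

\bibitem[Val77]{Val77}
L.~G. Valiant.
Graph-theoretic arguments in low-level complexity. MFCS 1977.

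\bibitem[Vio19]{Vio19}
E.~Viola.
Lower bounds for data structures with space close to maximum imply circuit lower
bounds. \emph{Theory of Computing}, 2019.

\bibitem[Wil13]{Wil13}
R.~Williams.
Improving exhaustive search implies superpolynomial lower bounds.
\emph{SIAM J. Comput.}, 2013.

\bibitem[Wil18]{Wil18}
R.~Williams.
Limits on representing Boolean functions by linear combinations of simple
functions: thresholds, ReLUs, and low-degree polynomials. CCC 2018.
arXiv:1802.09121.

\bibitem[YZ05]{YZ05}
R.~Yuster and U.~Zwick.
Fast sparse matrix multiplication. \emph{ACM Trans. Algorithms}, 2005.

\end{thebibliography}
\end{document}
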